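\documentclass[10pt]{amsart}
\usepackage{amssymb, amsfonts}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cl}[Thm]{Claim}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}

\newcommand{\B}[1]{\mathbb{#1}}
\newcommand{\cc}[1]{\mathcal{#1}}
\newcommand{\Qp}{\B{Q}_p}
\newcommand{\Fp}{\B{F}_p}
\newcommand{\Fl}{\B{F}_{\ell}}
\newcommand{\Zl}{\B{Z}_{\ell}}
\newcommand{\Zn}{\B{Z}/\ell^{\nu}}
\newcommand{\La}{\Lambda}
\newcommand{\Gm}{\Gamma}
\newcommand{\al}{\alpha}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\smallsetminus}
\newcommand{\Ch}{\mathbf{C}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\BC}{\operatorname{BC}}
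\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lat}{\operatorname{Lat}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\sst}{\operatorname{ss}}
\newcommand{\re}[1]{\ref{E:#1}}
\newcommand{\rl}[1]{Lemma~\ref{L:#1}}
\newcommand{\rp}[1]{Proposition~\ref{P:#1}}
\newcommand{\rt}[1]{Theorem~\ref{T:#1}}

\begin{document}

\title{Stable cohomology of Rapoport--Zink towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the integral $\ell$-adic cohomology of the Rapoport--Zink tower of an isoclinic $p$-divisible group in a range of degrees, which tends to infinity as the height and the dimension become more divisible. In this range, and for all $\ell\neq p$, every connected component of every pro-$p$ level has the cohomology ring of $BU\times\Omega B\SL(\Fp)^+$.

The answer thus depends neither on the level nor on the slope, and its torsion is governed by the algebraic $K$-theory of $\Fp$.
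\end{abstract}
\maketitle

\tableofcontents

\section*{Formulation of results}

\begin{Emp} \label{E:not}
{\bf Notation.}
(a) We fix distinct primes $p$ and $\ell$, and a complete algebraically closed extension $C$ of $W(\ov{\B{F}}_p)[1/p]$. Cohomology of spaces over $C$ is \'etale cohomology, and Tate twists are trivialized.

\smallskip

(b) Let $0<k<n$, and let $\B{X}$ be an isoclinic $p$-divisible group over $\ov{\B{F}}_p$ of height $n$ and dimension $k$. Rapoport and Zink \cite{RZ} attach to $\B{X}$ a tower $\{\cc{M}_K\}$ of smooth rigid spaces over $C$ of dimension $k(n-k)$, indexed by the compact open subgroups $K\subseteq\GL_n(\Qp)$. It classifies deformations of $\B{X}$ up to quasi-isogeny, with a level structure.
\end{Emp}

\begin{Emp}
{\bf The problem.}
One would like to know the individual cohomology groups of the $\cc{M}_K$, with integral coefficients. For the Lubin--Tate tower, that is, for $k=1$, Boyer computed them rationally \cite{Bo1} and proved that they have no torsion \cite{Bo2}. For general $k$ the problem is open. We solve its stable form, in which the degree is fixed while $n$ and $k$ grow.
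\end{Emp}

\begin{Emp} \label{E:range}
{\bf The stable range.}
(a) Let $R\geq 0$ be an integer. We call the pair $(n,k)$ {\em $R$-stable} if $n$ and $k$ have a common divisor $g$ such that
\[
g\geq R+5\quad\text{and}\quad n-k\geq(3R+6)g.
\]

(b) This holds, for instance, when both $n$ and $k$ are divisible by $3(R+2)(R+5)$. So $R$-stable pairs exist for every slope $k/n\in(0,1)$.
\end{Emp}

\begin{Emp} \label{E:limit}
{\bf The limit space.}
(a) Let $B\SL(\Fp)^+$ be the plus construction on the classifying space of $\bigcup_n\SL_n(\Fp)$. It is simply connected, and by Quillen \cite{Qu} its higher homotopy groups are
\[
K_{2j-2}(\Fp)=0\quad\text{and}\quad K_{2j-1}(\Fp)\simeq\B{Z}/(p^j-1),\qquad j\geq 2.
\]

(b) Let $BU$ be the classifying space of the infinite unitary group, and put
\[
\bS:=BU\times\Omega B\SL(\Fp)^+,
\]
where $\Omega$ denotes the based loop space.
\end{Emp}

\begin{Thm} \label{T:main}
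Assume that $(n,k)$ is $R$-stable. Let $K\subseteq\GL_n(\Qp)$ be an open pro-$p$ subgroup, and let $Y$ be a connected component of $\cc{M}_K$. Then there are isomorphisms
\[
H^i(Y,\Zn)\simeq H^i(\bS,\Zn),\qquad i\leq R,\quad\nu\geq 1,
\]
compatible with cup products and with change of $\nu$.
\end{Thm}

These groups are finite, so the same description holds for $H^i(Y,\Zl)=\varprojlim_{\nu}H^i(Y,\Zn)$. Here are the first consequences.

\begin{Cor} \label{C:main}
In the situation of \rt{main}, let $e$ be the smallest integer $\geq 2$ such that $\ell$ divides $p^e-1$, and let $i\leq R$.

\smallskip

(a) We have $H^i(Y,\Zl)\otimes\B{Q}\simeq H^i(BU,\B{Q}_{\ell})$.

\smallskip

(b) If $i<2e-1$, then $H^i(Y,\Zl)\simeq H^i(BU,\Zl)$.

\smallskip

(c) If $i=2e-1$, then $H^i(Y,\Zl)\simeq K_{2e-1}(\Fp)\otimes\Zl\simeq\Zl/(p^e-1)\neq 0$.
\end{Cor}

For example, when $R\geq 3$ we get $H^1=0$, $H^2\simeq\Zl$ and $H^3\simeq\Zl/(p^2-1)$ for all $\ell\neq p$.

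\begin{Emp}
{\bf Remarks.}
(a) The case $i=0$ of \rt{main} is contained in Chen's description of the connected components of the tower \cite{Che}, which Gleason, Lim and Xu \cite{GLX} extended to general groups. The results around the Kottwitz conjecture (see \cite{HKW, Ha}) concern alternating sums, or supercuspidal parts, with rational coefficients. They do not see the groups computed here.

\smallskip

(b) \rt{main} is a local counterpart of the results of Charney \cite{Cha} and Calegari \cite{Ca} on the stable homology of congruence subgroups. The passage from a trivial action to a homotopy fiber in Section~\ref{S:main} follows the pattern of that theory.

\smallskip

(c) Some hypothesis on $(n,k)$ is necessary, since the Lubin--Tate tower has nonzero $H^1$. We have not optimized the bounds of Section~\re{range}. The theorem says nothing about degrees near the middle one.
\end{Emp}

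\begin{Emp}
{\bf Outline of the argument.}
(a) The main step shows that $\SL_n(\Qp)$ acts trivially on the cohomology in low degrees. At infinite level the tower classifies embeddings of $\cc{O}^n$ into a semistable bundle on the Fargues--Fontaine curve. Dividing by the sections, one block at a time, expresses a Jacquet module of its homology through a composition of correspondences. Each of them is an averaging operator, which makes the action of the automorphism group of the bundle trivial in one more degree. Twisted Jacquet modules are handled by a K\"unneth argument, and together these modules detect every representation.

\smallskip

(b) At the level $\GL_n(\B{Z}_p)$, we compare the special fiber with the affine Grassmannian cell by cell. This gives the factor $BU$.

\smallskip

(c) By part~(a), the tower is approximated by the homotopy fiber of a map from its bottom level to $B\SL(\Fp)^+$. This map is null-homotopic, because the source has even cohomology and the target has odd homotopy.

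\smallskip

(d) Several techniques are borrowed. Hecke correspondences are used as averaging operators, on the level of characters, by Fu \cite{Fu}. Treating Whittaker models through successive quotients by $\cc{O}$ goes back to Laumon \cite{La}. Our dimension estimates are of the kind found in \cite{BFH, GL}. The cells in part~(b) are those of \cite{dJO, Vi}, and we study them with the Lang map, as in \cite{GHKR}.
\end{Emp}

\begin{Emp}
{\bf Plan of the paper.}
Section~\ref{S:tower} describes the tower at infinite level and states Propositions~\ref{P:triv} and~\ref{P:hyp}. Section~\ref{S:main} derives the theorem from them. Sections~\ref{S:dim} and~\ref{S:ext} contain the geometric preparations. The two propositions are proved in Sections~\ref{S:triv} and~\ref{S:hyp}.
\end{Emp}

\section{The tower at infinite level} \label{S:tower}

\begin{Emp} \label{E:conv}
{\bf Homology.}
We use the six operations of \cite{Sc}. Outside of Sections~\ref{S:main} and~\ref{S:hyp}, sheaves and representations have coefficients in $\La:=\ov{\B{F}}_{\ell}$.

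\smallskip

(a) A {\em space} is a partially proper locally spatial diamond over $C$ of finite transcendence dimension. {\em Smooth} means $\ell$-cohomologically smooth of pure dimension. A torsor under a $p$-adic Lie group is assigned the same dimension as its base. For a space $Y$ of dimension $d$ and a complex $\cc{L}$ on it, we put
\[
\Ch(Y,\cc{L}):=R\Gm_c(Y,\cc{L})[2d],\qquad H_i(Y,\cc{L}):=H^{2d-i}_c(Y,\cc{L}),
\]
and we omit $\cc{L}$ when $\cc{L}=\La$. The same notation applies to quasi-compact open subsets. If $Y$ is smooth with trivial dualizing sheaf and $\cc{L}$ is a local system of rank one, then the dual of $H_i(Y,\cc{L})$ is $H^i(Y,\cc{L}^{-1})$.

\smallskip

(b) When a $p$-adic Lie group $J$ acts on $Y$, the complex $\Ch(Y)$ is an object of the derived category $D(J)$ of smooth representations (\cite[Theorem~V.1.1]{FS}).

\smallskip

(c) Let $\pi:Y\to B$ be a torsor under a unimodular $p$-adic Lie group $J$. A smooth representation $V$ of $J$ defines a sheaf $\cc{L}_V$ on $B$. The functors $V\mapsto\cc{L}_V$ and $\pi_!$ are exact, and $\pi_!\La=\cc{L}_{C_c^{\infty}(J)}$. Every $V$ has a left resolution by direct sums of copies of $C_c^{\infty}(J)$. The projection formula therefore gives
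\begin{equation} \label{Eq:HS}
\Ch(B,\cc{L}\otimes\cc{L}_V)\simeq\Ch(Y,\pi^*\cc{L})\otimes^L_JV
\end{equation}
for every sheaf $\cc{L}$ on $B$. If $J$ is a union of pro-$p$ groups, then $\otimes_J$ is exact.
\end{Emp}

\begin{Emp} \label{E:curve}
{\bf Vector bundles.}
Bundles are vector bundles on the relative Fargues--Fontaine curve of $\Qp$, and $\infty$ is the divisor defined by $C$. We write $\BC(\cc{V})$ for the space of sections of $\cc{V}$. We need the following facts from \cite[II.2.5, II.2.19, II.3.5, III.5.1, III.5.3 and V.2.1]{FS}.

\smallskip

(a) If $\cc{V}$ has positive slopes, then $\BC(\cc{V})$ and $\Ext^1(\cc{V},\cc{O})$ are connected and smooth of dimension $\deg\cc{V}$, and $\Ch(\BC(\cc{V}))\simeq\La$. If the slopes lie in $(0,1]$, then $\BC(\cc{V})$ is a perfectoid open polydisc. We have $\BC(\cc{O})=\Qp$, and $H^1(\cc{O})$ vanishes pro-\'etale locally.

\smallskip

(b) In a family of bundles, the loci of constant isomorphism type are locally closed, and the semistable locus is open. Over the locus of type $\cc{V}$, the isomorphisms with $\cc{V}$ form a torsor under $\Aut(\cc{V})$.

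\smallskip

(c) The group $\Aut(\cc{V})$ is an extension of a reductive $p$-adic group by a group $\cc{U}$. The latter is an iterated extension of spaces $\BC(\cc{W})$, where the $\cc{W}$ have positive slopes. Its dimension $\delta(\cc{V})$ is the degree of the positive slope part of $\cc{V}\otimes\cc{V}^{\vee}$.
\end{Emp}

\begin{Emp} \label{E:N}
{\bf Modifications.}
(a) For $a>k$, let $\cc{E}_a$ be the semistable bundle of rank $a$ and degree $k$. We fix an isomorphism $\det\cc{E}_a\simeq\cc{O}(k\infty)$. Let $J_a$ be the group of automorphisms of $\cc{E}_a$ of determinant one.

Then $J_a=\SL_h(D)$, where $h=\gcd(a,k)$ and $D$ is a division algebra, and $\dim J_a=a^2-1$. For $h\geq 2$ this group is perfect, and its proper normal subgroups are finite.

\smallskip

(b) Let $\cc{N}_a$ be the space of embeddings $\cc{O}^a\to\cc{E}_a$ whose cokernel is locally free of rank $k$ on $\infty$, and whose determinant is the canonical section of $\cc{O}(k\infty)$. The group $\SL_a(\Qp)\times J_a$ acts on it.

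\smallskip

(c) A point $W\subseteq C^a$ of the Grassmannian $\Gr(k,a)$ defines a bundle $\cc{E}_W$ of degree $k$, lying between $\cc{O}^a$ and $\cc{O}(\infty)^a$. The space $\cc{N}_a$ is a $J_a$-torsor over the open locus $\Gr(k,a)^{\sst}$ where $\cc{E}_W$ is semistable. So $\dim\cc{N}_a=k(a-k)$.

\smallskip

(d) Put $\cc{N}:=\cc{N}_n$ and $\Gm:=\SL_n(\Qp)$. By \cite[Proposition~23.3.1 and Theorem~24.2.5]{SW}, we have $\cc{M}_K=\cc{M}_{\infty}/K$, where $\cc{M}_{\infty}$ is defined like $\cc{N}$, but with no condition on the determinant. Hence each fiber of $\det:\cc{M}_K\to\Qp^{\times}/\det K$ has the form $\cc{N}/K'$, where $K'$ is the intersection of $\Gm$ with a conjugate of $K$.
\end{Emp}

The theorem rests on the following two statements.

\begin{Prop} \label{P:triv}
Let $t\geq 0$, and let $g\geq 3$ be a common divisor of $n$ and $k$ such that $2g-2\geq t$ and $n-k\geq(3t+3)g$. Then $\Gm\times J_n$ acts trivially on $H_i(\cc{N})$ for all $i\leq t$, and $H_0(\cc{N})=\La$.
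\end{Prop}

\begin{Prop} \label{P:hyp}
Assume that $m:=\min(k,n-k)\geq 2$, and let $Y_0$ be a connected component of $\cc{M}_{\GL_n(\B{Z}_p)}$. Then there are isomorphisms $H^i(Y_0,\Zn)\simeq H^i(BU,\Zn)$ for $i\leq m-2$, compatible with cup products and with change of $\nu$.
\end{Prop}

\section{Proof of the Main Theorem} \label{S:main}

\begin{Emp}
\begin{proof}[Proof of \rt{main}]
Put $r:=R+3$. Since $(n,k)$ is $R$-stable, \rp{triv} applies with $t=R+1$, and \rp{hyp} applies in all degrees $\leq r$.

\smallskip

{\bf Step 1.} We reduce to a single level. For an open pro-$p$ subgroup $K\subseteq\Gm$ we have $H_i(\cc{N}/K)=H_i(\cc{N})_K$ by \eqref{Eq:HS}. For $i\leq R+1$ this equals $H_i(\cc{N})$. In particular $\cc{N}/K$ is connected, so by Section~\re{N}(d) the component $Y$ is of this form.

For $K'\subseteq K$, the pullback $R\Gm(\cc{N}/K,\Zn)\to R\Gm(\cc{N}/K',\Zn)$ is split by the normalized trace. By Poincar\'e duality, the complementary summand has no cohomology in degrees $\leq R+1$ when $\nu=1$. By d\'evissage, the same holds for all $\nu$.

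We may therefore assume that $Y=\cc{N}/K_1$, where $K_1$ is the kernel of $\SL_n(\B{Z}_p)\to S:=\SL_n(\Fp)$. Then $Y$ is an $S$-torsor over $Y_0:=\cc{N}/\SL_n(\B{Z}_p)$, which is a connected component of $\cc{M}_{\GL_n(\B{Z}_p)}$. The group $S$ acts trivially on $H^i(Y,\Fl)$ for $i\leq R+1$.

\smallskip

{\bf Step 2.} We pass to homotopy types. Let $\{T_{\al}\}$ be the pro-space attached to the \'etale topos of $Y_0$ (see \cite{AM} and \cite[Section~7.1.6]{Lu}). After passing to a cofinal system, the torsor $Y$ is classified by compatible maps $T_{\al}\to BS$. Let $\wt{T}_{\al}\to T_{\al}$ be the corresponding coverings. For finite constant coefficients we have
\[
H^*(Y_0)=\colim H^*(T_{\al})\quad\text{and}\quad H^*(Y)=\colim H^*(\wt{T}_{\al}).
\]

Let $B$ be the $r$-th Postnikov truncation of the localization of $B\SL(\Fp)^+$ at $\ell$. We have $n\geq 2r+2$. By homological stability \cite{vdK}, the map $BS\to B$ is therefore an isomorphism on $H^i(-,\Fl)$ for $i\leq r$.

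We claim that the composition $T_{\al}\to BS\to B$ is null-homotopic for large $\al$. Suppose that this is known after projection to the $(j-1)$-st truncation of $B$, where $j\leq r$. The map to the $j$-th truncation then comes from a class in $H^j(T_{\al},\pi_jB)$. If $j$ is even, then $\pi_jB=0$. If $j$ is odd, then $\pi_jB$ is a finite cyclic $\ell$-group, and $H^j(Y_0,\pi_jB)=0$ by \rp{hyp}. In both cases the class vanishes once $\al$ is increased, and the claim follows by induction on $j$.

Fix a null-homotopy at one index, and consider only larger $\al$. The homotopy fiber of $T_{\al}\to B$ is then $T_{\al}\times\Omega B$. We obtain compatible maps of fiber sequences
\[
(\wt{T}_{\al}\to T_{\al}\to BS)\longrightarrow(T_{\al}\times\Omega B\to T_{\al}\to B).
\]

\smallskip

{\bf Step 3.} We show by induction on $q\leq R+1$ that the map
\begin{equation} \label{Eq:comp}
\colim H^q(T_{\al}\times\Omega B,\Fl)\to H^q(Y,\Fl)
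\end{equation}
is bijective. For a fibration $\pi:T\to B'$ with connected base and fiber $\Phi$, put $\cc{K}:=\tau_{<q}R\pi_*\Fl$. There is a natural exact sequence
\[
H^q(B',\cc{K})\to H^q(T)\to H^q(\Phi)^{\pi_1B'}\to H^{q+1}(B',\cc{K})\to H^{q+1}(T).
\]
We compare these sequences for our two fibrations, in the colimit over $\al$.

The second and fifth terms agree. The first and fourth are computed by the rows of the Serre spectral sequence below the $q$-th. In these rows the coefficients are constant, by Step~1, and they agree, by induction. So the rows agree in the columns $\leq r$. As $q+2\leq r$, the first and fourth terms agree too. The five lemma and the triviality of the $S$-action on $H^q(Y,\Fl)$ complete the induction.

By d\'evissage, \eqref{Eq:comp} is also bijective with coefficients in $\Zn$, for $q\leq R$. In degrees $\leq r$ the groups $H^*(Y_0,\Zn)\simeq H^*(BU,\Zn)$ are free. In degrees $\leq R$ the space $\Omega B$ has the $\Zn$-cohomology of $\Omega B\SL(\Fp)^+$. The K\"unneth formula now identifies the source of \eqref{Eq:comp} with $H^q(\bS,\Zn)$. All maps used are multiplicative and compatible with change of $\nu$.
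\end{proof}
\end{Emp}

\begin{Emp}
\begin{proof}[Proof of Corollary~\ref{C:main}]
The space $\Omega B\SL(\Fp)^+$ is simply connected with finite homotopy groups, so its reduced homology groups are finite. This gives part~(a). Its first homotopy group with a nonzero $\ell$-part is $\pi_{2e-2}=K_{2e-1}(\Fp)$. By the theorems of Hurewicz and of universal coefficients, its first nonzero reduced cohomology group over $\Zl$ is $H^{2e-1}\simeq\Zl/(p^e-1)$. Parts~(b) and (c) follow by the K\"unneth formula.
\end{proof}
\end{Emp}

\section{Dimension estimates and connected components} \label{S:dim}

\begin{Emp} \label{E:cd}
{\bf Cohomological dimension} (compare \cite[Section~2]{GL}).
We write $\cd Z\leq d$ if $H^j_c(Z,\cc{L})=0$ for all sheaves $\cc{L}$ on $Z$ and all $j>2d$.

\smallskip

(a) Such a bound passes to locally closed subspaces, and it can be checked on the strata of a finite stratification. If $Z'\to Z$ is smooth of relative dimension $e$ and $\cd Z\leq d$, then $\cd Z'\leq d+e$.

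\smallskip

(b) For a torsor $\pi:Y\to B$ as in Section~\re{conv}(c), the bounds $\cd Y\leq d$ and $\cd B\leq d$ are equivalent. Indeed, $\pi_!$ is exact, and every sheaf on $B$ has a left resolution by sheaves in its image. In particular, a torsor over a smooth space has no homology in negative degrees.

\smallskip

(c) Let $Y$ have dimension $d$. We call an open subspace $Y^{\circ}\subseteq Y$ {\em $g$-large} if $\cd(Y\sm Y^{\circ})\leq d-g$. In this case excision gives, for every sheaf $\cc{L}$ on $Y$,
\[
H_i(Y^{\circ},\cc{L})\simeq H_i(Y,\cc{L}),\qquad i\leq 2g-2.
\]
Taking for $\cc{L}$ the dualizing sheaf, we see that a $1$-large open subspace of a connected smooth space is connected.
\end{Emp}

\begin{Lem} \label{L:newton}
(a) Let $Z$ be a space with a family of bundles of constant type $\cc{V}$, and let $\wt{Z}\to Z$ be its $\Aut(\cc{V})$-torsor. If $\cd\wt{Z}\leq d$, then $\cd Z\leq d-\delta(\cc{V})$.

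\smallskip

(b) Let $\cc{V}$ have rank $a>k$ and degree $k$. If $\cc{V}$ is not semistable, then $\delta(\cc{V})\geq\gcd(a,k)$. If $\cc{V}$ has a slope $\geq 1$, then $\delta(\cc{V})\geq a-k$.
\end{Lem}

\begin{proof}
(a) Consider $f:\wt{Z}\to\wt{Z}/\cc{U}$. By Sections~\re{curve}(a),(c), the complex $f_!\La$ is an invertible sheaf placed in degree $2\delta(\cc{V})$. The projection formula gives $\cd(\wt{Z}/\cc{U})\leq d-\delta(\cc{V})$. Now apply Section~\re{cd}(b).

\smallskip

(b) Let $\cc{V}_1\subseteq\cc{V}$ be the first step of the Harder--Narasimhan filtration, of rank $r$ and degree $e$. Then
\[
\delta(\cc{V})\geq\deg\big(\cc{V}_1\otimes(\cc{V}/\cc{V}_1)^{\vee}\big)=ae-kr.
\]
This is a positive multiple of $\gcd(a,k)$. It is at least $a-k$ when $e\geq r$.
\end{proof}

\begin{Lem} \label{L:grass}
If $a>k$, and $g$ divides $a$ and $k$, then $\Gr(k,a)^{\sst}$ is $g$-large in $\Gr(k,a)$.
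\end{Lem}

\begin{proof}
Let $Z$ be the stratum where $\cc{E}_W\simeq\cc{V}$. Then $\wt{Z}$ classifies embeddings $\cc{O}^a\to\cc{V}$ with cokernel locally free of rank $k$ on $\infty$. It is a $\GL_a(\Qp)$-torsor over an open subset of the Grassmannian of the fiber $\cc{V}_{\infty}$. Hence $\cd\wt{Z}\leq k(a-k)$, and \rl{newton} applies.
\end{proof}

\begin{Lem} \label{L:comp}
Let $Y\to B$ be a torsor under a $p$-adic Lie group $J$, where $B$ is connected and smooth.

\smallskip

(a) The group $J$ acts transitively on the set of connected components of $Y$.

\smallskip

(b) Assume that $Y$ is connected and that the dualizing sheaf of $B$ is trivial. Then $H_0(Y)=\La$, and $H_0(Y,\cc{L})=0$ for every nontrivial local system $\cc{L}$ of rank one on $Y$.
\end{Lem}

\begin{proof}
(a) A quasi-compact open subset of a smooth space has finite-dimensional $H^0$ (see \cite[Proposition~23.12]{Sc}). So smooth spaces are locally connected.

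Choose a point $y\in Y$ and an open pro-$p$ subgroup $K\subseteq J$. For an open normal subgroup $K'\subseteq K$, let $Y_{K'}$ be the component of $Y/K'$ containing the image of $y$. Then $Y':=\varprojlim Y_{K'}$ is a torsor over $Y_K$ under a closed subgroup $H\subseteq K$.

The pro-$p$ group $H$ is topologically finitely generated, so its Frattini subgroup $\Phi$ is open. The finite covering $Y'/\Phi\to Y_K$ is connected. It therefore stays connected over every sufficiently large connected quasi-compact open $V\subseteq Y_K$. A closed subgroup of $H$ which surjects onto $H/\Phi$ is equal to $H$. Hence the preimage of $V$ in each $Y_{K'}$ is connected, and so is its preimage $\wt{V}$ in $Y'$.

It follows that $Y'$ is the connected component of $y$. The set $KY'$ is the preimage of $Y_K$, so it is open. Thus the $J$-orbits of components partition $B$ into open subsets, and there is only one orbit.

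\smallskip

(b) Now $Y=Y'$ is the filtered union of the connected quasi-compact open subsets $\wt{V}$. On $\wt{V}$ the local system $\cc{L}$ descends to $\wt{V}/K'$ for small $K'$. So $H_0(Y,\cc{L})$ is a filtered colimit of the spaces $H_0(\wt{V}/K',\cc{L})$, whose duals are $H^0(\wt{V}/K',\cc{L}^{-1})$.

For $\cc{L}=\La$ these spaces are one-dimensional, with bijective transition maps. If $\cc{L}$ is nontrivial, then it is nontrivial on all large $\wt{V}$, and the spaces vanish.
\end{proof}

\section{Spaces of extensions} \label{S:ext}

In this section $g\geq 3$ is a divisor of $k$, and $a>a'>k$ are multiples of $g$. We put $r:=a-a'$.

\begin{Emp} \label{E:P}
{\bf Notation.}
(a) Let $\cc{P}=\cc{P}(a,a')$ be the space of exact sequences
\[
0\longrightarrow\cc{O}^r\xrightarrow{(s_1,\ldots,s_r)}\cc{E}_a\longrightarrow\cc{E}_{a'}\longrightarrow 0
\]
which are compatible with the fixed identifications of the determinants. The groups $J_a$, $J_{a'}$ and $\SL_r(\Qp)$ act on it, and these actions commute.

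\smallskip

(b) The space $\cc{P}$ is a $J_{a'}$-torsor over the open subspace $\cc{I}\subseteq\BC(\cc{E}_a)^r$ where $\cc{O}^r\to\cc{E}_a$ is a subbundle with semistable quotient. So $\dim\cc{P}=rk$.

\smallskip

(c) The space $\cc{P}$ is also a $J_a$-torsor over the open subspace $\cc{X}\subseteq\Ext^1(\cc{E}_{a'},\cc{O}^r)$ of semistable extensions. Here we use that there are no nonzero maps $\cc{E}_{a'}\to\cc{O}$, so that extensions have no automorphisms.
\end{Emp}

\begin{Lem} \label{L:large}
The open subspaces $\cc{I}\subseteq\BC(\cc{E}_a)^r$ and $\cc{X}\subseteq\Ext^1(\cc{E}_{a'},\cc{O}^r)$ are $g$-large.
\end{Lem}

\begin{proof}
All bundles below have degree $k$ and non-negative slopes, so only finitely many types occur.

Let $Z$ be the locus of extensions with middle term $\cc{V}$. Then $\wt{Z}$ is the space of exact sequences $\cc{O}^r\to\cc{V}\to\cc{E}_{a'}$. It is an $\Aut(\cc{E}_{a'})$-torsor over an open subspace of $\BC(\cc{V})^r$. So $\cd\wt{Z}\leq rk$, and the assertion for $\cc{X}$ follows from \rl{newton}.

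For $0\leq j\leq r$, let $\cc{I}'_j\subseteq\BC(\cc{E}_a)^j$ be the open locus where $\cc{O}^j\to\cc{E}_a$ is a subbundle. Let $\cc{I}_j\subseteq\cc{I}'_j$ be the open locus where all slopes of the quotient are $<1$. We get a chain of open subspaces
\[
\BC(\cc{E}_a)^r\supseteq\cc{I}_1\times\BC(\cc{E}_a)^{r-1}\supseteq\cdots\supseteq\cc{I}_r\supseteq\cc{I},
\]
and it suffices to show that each is $g$-large in the preceding one.

Let $Z\subseteq\cc{I}'_j$ be the locus where the quotient has type $\cc{V}$. Being a quotient of $\cc{E}_a$, the bundle $\cc{V}$ has positive slopes. The space $\wt{Z}$ is an $\Aut(\cc{E}_a)$-torsor over an open subspace of $\Ext^1(\cc{V},\cc{O}^j)$. Hence $\cd Z\leq jk-\delta(\cc{V})$. Since $a-j-k\geq g$, \rl{newton}(b) shows that $\cc{I}_j$ is $g$-large in $\cc{I}'_j$, and that $\cc{I}$ is $g$-large in $\cc{I}'_r$.

It remains to bound the complement of $\cc{I}'_j$ in $\cc{I}_{j-1}\times\BC(\cc{E}_a)$. A bundle with slopes $<1$ receives no nonzero map from $\cc{O}(1)$, so its nonzero sections vanish nowhere. The complement is therefore the locus where $s_j$ is a $\Qp$-linear combination of $s_1,\ldots,s_{j-1}$. This is $\cc{I}_{j-1}\times\Qp^{j-1}$, for which $\cd\leq(j-1)k\leq jk-g$.
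\end{proof}

\begin{Lem} \label{L:conn}
The space $\cc{P}$ is connected.
\end{Lem}

\begin{proof}
By \rl{large}, both $\cc{I}$ and $\cc{X}$ are connected. By \rl{comp}(a), each of the groups $J_a$ and $J_{a'}$ acts transitively on the set of components of $\cc{P}$.

Let $\Delta\subseteq J_a\times J_{a'}$ be the stabilizer of a component. It is closed, and it surjects onto both factors. So $\Delta\cap J_a$ and $\Delta\cap J_{a'}$ are normal subgroups of $J_a$ and $J_{a'}$. If $\cc{P}$ were disconnected, both would be proper, hence finite. Then $a^2-1=\dim\Delta=a'^2-1$, which is false.
\end{proof}

\begin{Emp} \label{E:av}
{\bf The averaging functor.}
We define
\[
A:D(J_{a'})\to D(J_a),\qquad A(V):=\Ch(\cc{I},\cc{L}_V).
\]
It commutes with direct sums. It is right $t$-exact, because $\cc{I}$ is smooth.
\end{Emp}

\begin{Lem} \label{L:av}
Let $V\in D(J_{a'})$ satisfy $H_i(V)=0$ for $i<0$, and let $0\leq j\leq 2g-2$. If $J_{a'}$ acts trivially on $H_i(V)$ for all $i<j$, then $J_a$ acts trivially on $H_i(A(V))$ for all $i\leq j$.
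\end{Lem}

\begin{proof}
Consider the first quadrant spectral sequence
\[
E^2_{u,v}=H_u(A(H_v(V)))\Longrightarrow H_{u+v}(A(V)).
\]
If $u>0$ and $u+v\leq j$, then $v<j$, so $E^2_{u,v}=H_u(\cc{I})\otimes H_v(V)$. This vanishes, since $H_u(\cc{I})=H_u(\BC(\cc{E}_a)^r)=0$ by \rl{large}.

Thus for $i\leq j$ the space $H_i(A(V))$ is a quotient of $H_0(A(H_i(V)))$. The latter is a quotient of a direct sum of copies of $H_0(A(C_c^{\infty}(J_{a'})))=H_0(\cc{P})$. By Lemmas~\ref{L:conn} and~\ref{L:comp}(b), the space $H_0(\cc{P})$ is one-dimensional, so the perfect group $J_a$ acts on it trivially.
\end{proof}

\begin{Emp} \label{E:twist}
{\bf Two local systems on $\cc{P}$.}
Let $\psi',\psi'':\Qp\to\La^{\times}$ be smooth characters.

\smallskip

(a) Let $\cc{E}^+$ be an extension of $\cc{E}_a$ by $\cc{O}$ which has positive slopes. Then $\BC(\cc{E}^+)\to\BC(\cc{E}_a)$ is a $\Qp$-torsor. Together with $\psi'$ it defines a local system $\cc{K}$ of rank one on $\BC(\cc{E}_a)$. We put $\cc{L}':=s_1^*\cc{K}$.

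\smallskip

(b) Let $s$ be a section of $\cc{E}_{a'}$. The lifts of $s$ to $\cc{E}_a/\langle s_1,\ldots,s_{r-1}\rangle$ form a $\Qp$-torsor over $\cc{P}$. Together with $\psi''$ it defines a local system $\cc{L}''$ of rank one.
\end{Emp}

\begin{Lem} \label{L:twist}
If $\psi'\neq 1$, then $H_0(\cc{P},\cc{L}'\otimes\cc{L}'')=0$.
\end{Lem}

\begin{proof}
By Lemmas~\ref{L:conn} and~\ref{L:comp}(b), it is enough to show that $\cc{L}'\otimes\cc{L}''$ is nontrivial. Suppose that it is trivial.

Let $h$ be the automorphism of $\cc{P}$ which replaces $s_1$ by $s_1+s_2$. Since $r\geq 3$, we have $h^*\cc{L}''\simeq\cc{L}''$. Since $\cc{K}$ comes from an extension of groups, we have $h^*\cc{L}'\simeq\cc{L}'\otimes s_2^*\cc{K}$. Hence $s_2^*\cc{K}$ is trivial on $\cc{P}$.

This local system is defined on $\cc{I}$. The perfect group $J_{a'}$ acts trivially on the line $H^0(\cc{P},s_2^*\cc{K})$, so $s_2^*\cc{K}$ is trivial already on $\cc{I}$. By \rl{large} and the K\"unneth formula,
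\[
H_0(\BC(\cc{E}_a),\cc{K})\simeq H_0(\cc{I},s_2^*\cc{K})\neq 0.
\]
But by \eqref{Eq:HS} the left side is $H_0(\BC(\cc{E}^+))\otimes_{\Qp}\psi'=\La\otimes_{\Qp}\psi'=0$, a contradiction.
\end{proof}

\section{Proof of \rp{triv}} \label{S:triv}

Let $g$ and $t$ be as in the proposition.

\begin{Emp} \label{E:chain}
{\bf Chains of quotients.}
Let $k<a_0<a_1<\cdots<a_N=n$ be multiples of $g$. Let $U\subseteq\Gm$ be the unipotent radical of the stabilizer of the flag formed by the subspaces $\Qp^{n-a_j}\subseteq\Qp^n$.

\smallskip

(a) Let $\cc{N}^{\circ}\subseteq\cc{N}$ be the open locus where each $\cc{O}^{n-a_j}\to\cc{E}_n$ is a subbundle with semistable quotient. We claim that $\cc{N}^{\circ}$ is $g$-large.

We can treat each $j<N$ separately, and work on $\Gr(k,n)$. The subsheaf $\cc{O}^{n-a_j}\subseteq\cc{E}_W$ is a subbundle exactly when $W\cap C^{n-a_j}=0$. This fails on a closed subvariety of codimension $a_j-k+1>g$. Its complement is a vector bundle over $\Gr(k,a_j)$, by the map sending $W$ to its image $\ov{W}\subseteq C^{a_j}$. There we have $\cc{E}_W/\cc{O}^{n-a_j}=\cc{E}_{\ov{W}}$, so the claim follows from \rl{grass}.

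\smallskip

(b) Put $\cc{P}_0:=\cc{N}_{a_0}$, and $\cc{P}_j:=\cc{P}(a_j,a_{j-1})$ for $j\geq 1$. Define spaces $Z_j$ with an action of $J_{a_j}$ by
\[
Z_0:=\cc{P}_0,\qquad Z_j:=(\cc{P}_j\times Z_{j-1})/J_{a_{j-1}}.
\]
Then $\cc{N}^{\circ}$ is a $U$-torsor over $Z_N$, equivariantly for $J_n$.

Indeed, a point of $\cc{N}^{\circ}$ gives the quotients $\cc{E}_n/\cc{O}^{n-a_j}$, and in each of them the images of the next block of sections. Identifying the quotients with the $\cc{E}_{a_j}$, we get a point of $Z_N$. Conversely, a point of $\cc{N}^{\circ}$ above a point of $Z_N$ amounts to a lift of all these sections to $\cc{E}_n$, and such lifts form a $U$-torsor.

\smallskip

(c) A smooth character $\psi$ of $U$ defines a local system $\cc{L}_{\psi}$ on $Z_N$. By parts~(a), (b) and \eqref{Eq:HS}, we have $J_n$-equivariant isomorphisms
\begin{equation} \label{Eq:jac}
H_i(\cc{N})\otimes_U\psi\simeq H_i(Z_N,\cc{L}_{\psi}),\qquad i\leq 2g-2.
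\end{equation}
\end{Emp}

\begin{Cl} \label{C:untw}
If $N\geq t+1$, then $J_n$ acts trivially on the Jacquet module $H_i(\cc{N})_U$ for all $i\leq t$.
\end{Cl}

\begin{proof}
Let $A_j$ be the averaging functor of the pair $(a_j,a_{j-1})$. Base change for the projection $Z_j\to\cc{P}_j/J_{a_{j-1}}$ gives $\Ch(Z_j)\simeq A_j(\Ch(Z_{j-1}))$. The complex $\Ch(Z_0)$ has no homology in negative degrees.

By \rl{av} and induction on $j$, the group $J_{a_j}$ acts trivially on $H_i(Z_j)$ whenever $i<j$ and $i\leq t$. Now take $j=N$ and use \eqref{Eq:jac}.
\end{proof}

\begin{Emp} \label{E:psi}
{\bf Notation.}
Let $U_B\subseteq\Gm$ be the group of upper unitriangular matrices, and let $\psi$ be a smooth character of $U_B$. For $0\leq j<N$, let $\psi_j$ be the restriction of $\psi$ to the root subgroup in position $(n-a_j,n-a_j+1)$. A character of $U_B$ depends only on the entries just above the diagonal. So $\psi|_U$ is the product of the $\psi_j$, each evaluated on its own entry.
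\end{Emp}

\begin{Cl} \label{C:tw}
If $\psi_j\neq 1$ for at least $2t+1$ indices $j\in\{1,\ldots,N-1\}$, then $H_i(\cc{N})\otimes_U\psi=0$ for all $i\leq t$.
\end{Cl}

\begin{proof}
The product $\wt{Z}:=\cc{P}_N\times\cdots\times\cc{P}_0$ is a torsor over $Z_N$ under $\prod_{j<N}J_{a_j}$. By \eqref{Eq:jac} and \eqref{Eq:HS}, it suffices to prove that $H_i(\wt{Z},\cc{L}_{\psi})=0$ for $i\leq t$.

On $\wt{Z}$ we have $\cc{L}_{\psi}=\bigotimes_{j<N}\cc{L}_j$, where $\cc{L}_j$ is described as follows. Let $\cc{E}_j^+$ be the quotient of $\cc{E}_{a_{j+1}}$ by all the sections given by $\cc{P}_{j+1}$, except for the last one. It is an extension of $\cc{E}_{a_j}$ by $\cc{O}$, and it has positive slopes. Then $\cc{L}_j$ is attached to $\psi_j$ and to the torsor of lifts to $\cc{E}_j^+$ of the first section given by $\cc{P}_j$. In particular, $\cc{L}_j$ is pulled back from $\cc{P}_{j+1}\times\cc{P}_j$.

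Choose a set $T\subseteq\{1,\ldots,N-1\}$ of $t+1$ indices with $\psi_j\neq 1$, no two of which are consecutive. Consider the projection
\[
f:\wt{Z}\to\prod_{j\notin T}\cc{P}_j.
\]
A geometric fiber of $f$ is $\prod_{j\in T}\cc{P}_j$, over some complete algebraically closed extension of $C$. The restriction of $\cc{L}_{\psi}$ to it is the exterior product of the local systems $\cc{L}_j\otimes\cc{L}_{j-1}$ on the factors $\cc{P}_j$.

Each of these has the form $\cc{L}'\otimes\cc{L}''$ of Section~\re{twist}, with $\psi'\neq 1$. The field $C$ in \rl{twist} is arbitrary, so each factor has homology only in degrees $\geq 1$. By the K\"unneth formula, the fiber has homology only in degrees $\geq t+1$.

The map $f$ is partially proper, so $f_!\cc{L}_{\psi}$ is overconvergent, and these fibers compute all of its stalks. The target of $f$ is a torsor over a smooth space. The Leray spectral sequence and Section~\re{cd}(b) now give the required vanishing.
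\end{proof}

The next statement is the existence of degenerate Whittaker models (compare \cite[Section~3]{BZ}).

\begin{Lem} \label{L:whit}
For every nonzero smooth representation $V$ of $\Gm$, there is a smooth character $\psi$ of $U_B$ such that $V\otimes_{U_B}\psi\neq 0$.
\end{Lem}

\begin{proof}
We prove this for representations of the subgroup $\SL_{n-1}(\Qp)\ltimes\Qp^{n-1}$, by induction on $n\geq 2$. Since $\ell\neq p$, a smooth representation of $\Qp^{n-1}$ is a sheaf on the group of its smooth characters, and the stalks are the twisted coinvariants. So some stalk of $V$ is nonzero. This settles the case $n=2$.

For $n\geq 3$, the group $\SL_{n-1}(\Qp)$ is transitive on the nontrivial characters. So there is a nonzero stalk at a character which depends only on the last coordinate. This stalk is a smooth representation of $\SL_{n-2}(\Qp)\ltimes\Qp^{n-2}$, to which the induction hypothesis applies.
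\end{proof}

\begin{Emp}
\begin{proof}[Proof of \rp{triv}]
We treat the two groups in turn.

\smallskip

{\bf Step 1.} Fix $i\leq t$, and put $V:=H_i(\cc{N})$. Let $a_0<\cdots<a_N$ be all the multiples of $g$ in $(k,n]$. Then $N-1=(n-k)/g-2\geq 3t+1$. Let $\psi$ be a smooth character of $U_B$.

Suppose first that $\psi_j=1$ for at least $t+1$ indices $j\in\{1,\ldots,N-1\}$. Let $U'$ be the group attached to the chain formed by these $a_j$ and $n$. Then $\psi$ is trivial on $U'$, so $V\otimes_{U_B}\psi$ is a quotient of $V_{U'}$. By Claim~\ref{C:untw}, the group $J_n$ acts on it trivially.

Otherwise $\psi_j\neq 1$ for at least $2t+1$ of these indices, and $V\otimes_{U_B}\psi=0$ by Claim~\ref{C:tw}.

For $\gamma\in J_n$, the subspace $(\gamma-1)V$ is a smooth representation of $\Gm$. Twisted Jacquet functors are exact, so we have just shown that all of them kill it. By \rl{whit} it is zero. Thus $J_n$ acts trivially on $V$.

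\smallskip

{\bf Step 2.} By \eqref{Eq:HS}, there is a $\Gm$-equivariant spectral sequence
\[
E^2_{u,v}=H_u(J_n,H_v(\cc{N}))\Longrightarrow H_{u+v}(\Gr(k,n)^{\sst}).
\]
In degrees $\leq t$, its abutment is the homology of $\Gr(k,n)$, by \rl{grass}. The group $\Gm$ acts trivially on this homology, since its action extends to a connected algebraic group.

By Step~1, we have $E^2_{0,v}=H_v(\cc{N})$ for $v\leq t$. In particular $H_0(\cc{N})=\La$. In general, $H_v(\cc{N})$ has a finite filtration whose graded pieces are a subspace of the abutment and subquotients of terms $E^2_{u,v'}$ with $v'<v$. By induction on $v$, the group $\Gm$ acts trivially on all these pieces. So it acts on $H_v(\cc{N})$ through a nilpotent group. Being perfect, it acts trivially.
\end{proof}
\end{Emp}

\section{Proof of \rp{hyp}} \label{S:hyp}

In this section the coefficients are $\Zn$, and all schemes over $\ov{\B{F}}_p$ are perfect.

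\begin{Emp} \label{E:lat}
{\bf Reduction to the special fiber.}
(a) Let $e_0,\ldots,e_{n-1}$ be a basis of a vector space over $W(\ov{\B{F}}_p)[1/p]$, and define $e_i$ for all $i\in\B{Z}$ by $e_{i+n}=pe_i$. Let $F$ be the Frobenius-semilinear map with $Fe_i=e_{i+k}$. Let $M_i$ be the lattice spanned by the $e_j$ with $j\geq i$.

Let $\Lat$ be the ind-scheme of lattices of the same volume as $M_0$. It is a component of the Witt vector affine Grassmannian, and it is ind-projective (\cite{Zh, BS}). Put
\[
X:=\{M\in\Lat\mid pM\subseteq FM\subseteq M\}.
\]

(b) Let $\mathfrak{M}$ be the part of the formal scheme of Rapoport and Zink where the quasi-isogeny has a given height. These parts are all isomorphic. By \cite[Proposition~3.11]{Zh}, the perfection of $\mathfrak{M}_{\rm red}$ is $X$. A different convention for Dieudonn\'e modules interchanges $k$ and $n-k$, which does not affect $m$.

\smallskip

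(c) By Grothendieck--Messing theory (\cite[Proposition~3.33]{RZ}), the formal scheme $\mathfrak{M}$ is, \'etale locally, the completion of a smooth $W(\ov{\B{F}}_p)$-scheme along a closed subscheme of its special fiber. By Berkovich's comparison theorem \cite[Theorem~3.1]{Be}, its complex of nearby cycles is the constant sheaf. Hence $H^*(\mathfrak{M}_C)\simeq H^*(X)$.

It is therefore enough to show that $H^i(X)\simeq H^i(BU)$ for $i\leq m-2$. The case $i=0$ then shows that the spaces $\mathfrak{M}_C$ are the connected components of $\cc{M}_{\GL_n(\B{Z}_p)}$.
\end{Emp}

\begin{Emp} \label{E:cells}
{\bf Cells.}
(a) Let $I$ be the group of linear automorphisms which preserve every $M_i$ and act trivially on every $M_i/M_{i+1}$. Its orbits on lattices are indexed by the subsets $A\subseteq\B{Z}$ which are bounded below, contain all large integers, and satisfy $A+n\subseteq A$. Namely, $S_A$ is the orbit of the lattice $M_A$ spanned by the $e_i$ with $i\in A$. It is an affine space, whose dimension is the cardinality of
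\[
\Sigma_A:=\{(b,c)\mid b\in A\sm(A+n),\ c\notin A,\ b<c\}.
\]

(b) Put $D_A:=\{M\in S_{A+k}\mid pM_A\subseteq M\subseteq M_A\}$. This is empty unless $A+n\subseteq A+k\subseteq A$. In that case it is a Schubert cell in a Grassmannian of $M_A/pM_A$. So it is an affine space, whose dimension is the cardinality of
\[
\Sigma'_A:=\{(b,c)\mid b\in(A+k)\sm(A+n),\ c\in A\sm(A+k),\ b<c\}.
\]

(c) We define the {\em width} of $A$ to be $\max(\B{Z}\sm A)-\min A$.
\end{Emp}

\begin{Lem} \label{L:lang}
Let $S_A\subseteq\Lat$. If $D_A$ is empty, then so is $X\cap S_A$. Otherwise $H^i_c(X\cap S_A)=0$ for all $i<\dim D_A$.
\end{Lem}

\begin{proof}
For $u\in I$ put $\lambda(u):=u^{-1}FuF^{-1}\in I$. Since $FM_A=M_{A+k}$, we have $uM_A\in X$ if and only if $\lambda(u)M_{A+k}\in D_A$.

Let $\ov{I}$ be the quotient of $I$ by the subgroup acting trivially on all $M_i/M_{i+r}$, where $r$ is large. It is a connected unipotent group, which acts on $S_A$ and on $S_{A+k}$. Conjugation by $F$ is a Frobenius endomorphism of $\ov{I}$, so $\lambda:\ov{I}\to\ov{I}$ is finite \'etale, by Lang's theorem.

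The orbit maps $\ov{I}\to S_A$ and $\ov{I}\to S_{A+k}$ are trivial fibrations in affine spaces of the same dimension $s$. So $\lambda$ restricts to a finite \'etale map
\[
(X\cap S_A)\times\B{A}^s\to D_A\times\B{A}^s.
\]
Hence $X\cap S_A$ is affine, and cohomologically smooth of dimension $\dim D_A$. The assertion follows from Artin's vanishing theorem and Poincar\'e duality.
\end{proof}

\begin{Lem} \label{L:width}
Let $S_A\subseteq\Lat$.

\smallskip

(a) If $A$ has width $<m$, then $S_A\subseteq X$, and every $M\in S_A$ satisfies $M_m\subseteq M\subseteq M_{-m}$.

\smallskip

(b) If $A$ has width $\geq m$, then each of the sets $\Sigma_A$ and $\Sigma'_A$ has at least $m-1$ elements.
\end{Lem}

\begin{proof}
Put $b_0:=\min A$ and $c_0:=\max(\B{Z}\sm A)$.

\smallskip

(a) Every $M\in S_A$ satisfies $M_{c_0+1}\subseteq M\subseteq M_{b_0}$. Hence both $FM$ and $pF^{-1}M$ lie in $M_{b_0+m}\subseteq M$, which means that $M\in X$. The condition on the volume gives $b_0\leq 0\leq c_0+1$. So $b_0\geq-m$ and $c_0+1\leq m$.

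\smallskip

(b) Both cardinalities are invariant under translation of $A$. So we may assume that $b_0=0$ and $c_0\geq m$. We attach to each $j$ with $0<j<m$ an element of each set.

If $j\in A$, we take $(j,c_0)\in\Sigma_A$ and $(j+k,c_0+k)\in\Sigma'_A$. Here we use that $j+k<n$.

If $j\notin A$, let $c$ be the smallest element of $A$ congruent to $j$ modulo $k$. Then $c>k$ and $c-k\notin A$. We take $(0,j)\in\Sigma_A$ and $(k,c)\in\Sigma'_A$.

Different $j$ give different elements.
\end{proof}

\begin{Emp}
\begin{proof}[Proof of \rp{hyp}]
We claim that $H^i_c(S_A\sm X)=0$ for every cell $S_A\subseteq\Lat$ and all $i\leq m-1$. If $A$ has width $<m$, then $S_A\sm X$ is empty. Otherwise we use the exact sequence
\[
H^{i-1}_c(X\cap S_A)\to H^i_c(S_A\sm X)\to H^i_c(S_A).
\]
Its first term vanishes by Lemmas~\ref{L:lang} and~\ref{L:width}(b). Its last term vanishes because $i<2(m-1)\leq 2\dim S_A$.

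Let $Z\subseteq\Lat$ be a closed finite union of cells. Since $Z$ is proper, the claim shows that $H^i(Z)\to H^i(Z\cap X)$ is bijective for $i\leq m-2$. All these groups are finite, and every quasi-compact open subset of $X$ lies in some $Z$. Passing to the limit over $Z$, we get $H^i(\Lat)\simeq H^i(X)$ for $i\leq m-2$.

Finally, since $2m\leq n$, the lattices $M\in\Lat$ with $M_m\subseteq M\subseteq M_{-m}$ form a Grassmannian $\Gr(m,2m)$. It is a closed union of cells, and by \rl{width} all other cells have dimension $\geq m-1$. Hence
\[
H^i(\Lat)\simeq H^i(\Gr(m,2m))\simeq H^i(BU),\qquad i\leq m-2.
\]
The last isomorphism is given by Chern classes, and all the others by restriction or specialization. So they are multiplicative and compatible with change of $\nu$. By Section~\re{lat}(c), this completes the proof.
\end{proof}
\end{Emp}

\end{document}
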